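# Subcubic High-Accuracy Optimization: Convex Minimization and Min-Max Problems with Best Responses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the arithmetic cost of solving black-box convex and convex-concave problems to high accuracy. Newton-type methods pay for a matrix factorization in each of polynomially many iterations in $1/\epsilon$. Cutting-plane methods depend only logarithmically on $\epsilon$, but the best of them use a number of operations that is cubic in the dimension. We give a randomized method that minimizes any Lipschitz convex function of $m$ variables with $\tilde O(m)$ subgradient queries and $\tilde O(m^{2.9})$ arithmetic operations, where $\tilde O$ hides only logarithmic factors, including all dependence on $\epsilon$. It also finds an $\epsilon$-saddle point of any convex-concave problem in which one player's best response can be computed. The method maintains a least-squares center that is never formed explicitly. It samples this center through Gaussian sketches prepared in batches, and it controls the large sampling error by querying near a slowly moving base point.

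## 1 Introduction

Let $\mathcal X\subset\mathbb R^m$ be the ball of radius $R$ about the origin, let $\mathcal Y\subset\mathbb R^n$ be compact and convex, and put $d=m+n$. We consider

$$\min_{x\in\mathcal X}\ \max_{y\in\mathcal Y}\ f(x,y), \tag{1.1}$$

where $f$ is convex in $x$ and concave in $y$. When $\mathcal Y$ is a single point, this is convex minimization.

Lin, Mertikopoulos and Jordan [1] measured second-order min-max methods by the linear algebra they consume. For functions with a Lipschitz Hessian, their method uses $O(\epsilon^{-2/3})$ Schur decompositions and $\tilde O(d^\omega\epsilon^{-2/3})$ operations, where $\omega$ is the matrix multiplication exponent. The iteration count was later reduced to $\tilde O(\epsilon^{-4/7})$ [2] and then to the optimal order $\epsilon^{-2/5}$ [3, 4, 5]. Reusing Hessians lowers the cost further [6], but it remains polynomial in $1/\epsilon$.

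At high accuracy the best bounds come from cutting-plane methods. Vaidya [7] needed $\tilde O(d)$ oracle calls and $\tilde O(d^{\omega+1})$ operations. Lee, Sidford and Wong [8] and Jiang, Lee, Song and Wong [9] reduced the arithmetic to $\tilde O(d^3)$. The exponent 3 has a simple origin. Each of $d$ steps applies a dense $d\times d$ matrix to a vector that is known only after the previous query, so fast matrix multiplication has nothing to batch. This leads to the following question.

> *Can a black-box method reach high accuracy with nearly linearly many oracle calls and less than cubic arithmetic?*

We show that it can, for convex minimization and for (1.1) with a best-response oracle. The argument has three parts.

1. A cutting-plane scheme whose center solves a least-squares problem needs only $\tilde O(m)$ rank-one changes in total.
2. Between batched matrix products, this center can be sampled at subquadratic cost. The sampling error is exactly Gaussian, but it is almost $\sqrt m$ times too large for a useful cut.
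3. We therefore query a point that lies only a fraction $1/\sqrt m$ of the way from a base point to the sample. Either this gives a cut at the center, or Gaussian isoperimetry shows that moving the base point lowers a quantile of the objective.

**Contribution.** Theorem 4.5 solves (1.1) with $\tilde O(m)$ best-response calls and $\tilde O(m^{2.9}+mn)$ operations. To our knowledge, it is the first subcubic bound with polylogarithmic dependence on accuracy for general Lipschitz convex minimization. The number of calls is optimal up to logarithms for small $\epsilon$ [10]. No smoothness is assumed, and both test problems of [1] have explicit best responses. With only a first-order oracle, the arithmetic bound $\tilde O(m^{2.9})$ still holds for convex-concave problems with $n\le m^{0.65}$ (Corollary 4.6). For two large players and no best-response oracle, we obtain only the known cubic order (Theorem 3.2).

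**Notations.** Norms are Euclidean unless indicated. For $H\succ0$ we write $\|u\|_H^2=u^\top Hu$ and $\|g\|_*^2=g^\top H^{-1}g$. The orthogonal projection onto a subspace $V$ is $\Pi_V$. The symbol $\tilde O$ hides fixed powers of the logarithms of the dimension, the inverse relative accuracy and the inverse failure probability.

## 2 Preliminaries

**Assumption 2.1.** The function $f$ is continuous on $2\mathcal X\times\mathcal Y$, convex and $G$-Lipschitz in $x$, and concave in $y$.

Put $\varphi(x)=\max_{y\in\mathcal Y}f(x,y)$.

**Definition 2.2.** A pair $(\hat x,\hat y)\in\mathcal X\times\mathcal Y$ is an *$\epsilon$-saddle point* if $\varphi(\hat x)-\min_{x\in\mathcal X}f(x,\hat y)\le\epsilon$.

**Definition 2.3.** On input $x\in2\mathcal X$, a *$\kappa$-best-response oracle* returns a point $\hat y\in\mathcal Y$ with $f(x,\hat y)\ge\varphi(x)-\kappa$, the value $f(x,\hat y)$, and a subgradient of $f(\cdot,\hat y)$ at $x$ of norm at most $G$.

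For convex minimization this is the usual first-order oracle. We count exact real arithmetic operations, comparisons, square roots and Gaussian samples at unit cost. Work done inside the oracle is counted separately.

We use the following published facts.

**Fact 2.4** ([11, 12]). Two $m\times m$ matrices can be multiplied in $O(m^{2.372})$ operations. The same bound holds for the inverse and the Cholesky factor of a positive definite matrix. An $m\times m$ matrix can be multiplied by an $m\times\lceil m^{0.32}\rceil$ matrix in $O(m^{2.001})$ operations.

**Fact 2.5** ([13, 14]). If a closed set has standard Gaussian measure at least $1/2$, a standard Gaussian vector lies farther than $r$ from it with probability at most $e^{-r^2/2}$. If $q\le s$, then with probability at least $1-2e^{-L}$ all singular values of a standard Gaussian $s\times q$ matrix lie within $\sqrt q+\sqrt{2L}$ of $\sqrt s$.

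## 3 Conceptual Algorithm and Convergence Analysis

We first describe the cutting-plane scheme with exact linear algebra. Its two operations are stated with the tolerances needed in Section 4.

### 3.1 Algorithmic scheme

Fix $c=1/200$ and $\eta=1/100$. The state is a list of *rows* $(a_j,b_j)\in\mathbb R^d\times\mathbb R$, initially empty. It determines

$$\Phi(u)=\|u\|^2+\sum_j(\langle a_j,u\rangle-b_j)^2,\qquad H=I+\sum_ja_ja_j^\top .$$

The *center* is $w=\arg\min\Phi$. The *residual* of row $j$ at $u$ is $\langle a_j,u\rangle-b_j$, and $r_j$ denotes its residual at $w$. A *cut* with a vector $g\ne0$ consists of the following two operations.

**Append.** Given a number $\nu$ and a point $\tilde w$ with

$$0.9\le\nu/\|g\|_*\le1.1,\qquad |\langle g,\tilde w-w\rangle|\le2\eta\|g\|_*, \tag{3.1}$$

add the row $a=cg/\nu$, $b=\langle a,\tilde w\rangle-1$.

**Halve.** In the updated state, take a set $\mathcal S$ and a point $w'$ with

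$$\{j:r_j<\tfrac12-2\eta\}\subseteq\mathcal S\subseteq\{j:r_j\le\tfrac12+2\eta\},\qquad\|w'-w\|_H\le\eta. \tag{3.2}$$

For each $j\in\mathcal S$, replace $a_j$ by $a_j/2$ and choose $b_j$ so that the residual at $w'$ doubles.

Halving weakens a row from which the center has moved away, and it leaves $\nabla\Phi(w')$ unchanged. Let $g_j,\nu_j,\tilde w_j$ be the data of the $j$th cut. Write $a_j=\gamma_jg_j$ and $\lambda_j=r_j\gamma_j$.

**Lemma 3.1.** After $t$ cuts, let $N$ be the total number of row halvings.

(a) Every $r_j$ is at least $0.45$. Each operation moves $w$ by at most $0.03$ in the norm of the smaller of the matrices $H$ before and after it.

(b) For every $u$,
$$\sum_j\lambda_j\big(\langle g_j,u-\tilde w_j\rangle-5\nu_j\big)\ge0.08N-0.03t-\tfrac12\|u\|^2 .$$

(c) If $N\le t/2$, then $1+t\max_j\|a_j\|^2\ge\exp(10^{-5}t/d)$.

Now let $f$ be convex-concave on all of $\mathbb R^m\times\mathbb R^n$, and let $F(z)\in\partial_xf(z)\times\partial_y(-f)(z)$.

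> **Algorithm 1** (LS-MinMax). For $t=1,\dots,T$:
>
> **STEP 1.** Set $z_t=w$ and $g=F(z_t)$. If $g=0$, return $z_t$.
>
> **STEP 2.** Append with $\nu=\|g\|_*$ and $\tilde w=w$.
>
> **STEP 3.** Halve with $\mathcal S=\{j:r_j\le1/2\}$ and $w'=w$.
>
> **Output:** $(\bar x,\bar y)=\sum_j\lambda_jz_j/\sum_j\lambda_j$.

**Theorem 3.2.** Suppose that $f$ has a saddle point in the unit ball, that $T\ge50$, and that $\|F\|\le G$ on the ball of radius $2\sqrt T$. Then, for every $u=(x,y)$,

$$f(\bar x,y)-f(x,\bar y)\le G\,(T+2\|u\|^2)\sqrt{\frac{T}{e^{10^{-5}T/d}-1}} .$$

Algorithm 1 uses $O(Td^2+T^2d)$ operations.

Taking $T=\tilde O(d)$ recovers the cubic order of [8, 9] through rank-one updates alone. The next section removes the dense matrix-vector product from a typical step.

## 4 Inexact Algorithm and Complexity Analysis

We now work in dimension $m$ and put $\tau=m^{-1/2}$. Problem (1.1) will be reduced to the following task.

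A *level problem* is given by a convex 1-Lipschitz function $h$ on $\mathbb R^m$ with $h(0)\le1$ and an accuracy $\epsilon\in(0,1)$. On input $p$, an oracle returns $(e,g)$ such that

$$\|g\|\le1,\qquad \ell(u):=e+\langle g,u-p\rangle\le h(u)\ \text{ for all }u,\qquad e\ge h(p)-\tau\epsilon/8 .$$

A *solution* is either a queried point with $e\le\epsilon$, or a nonnegative combination of returned minorants $\ell$ that is positive on the unit ball.

For a failure probability $\delta$ and a large absolute constant $C_0$, set

$$L=C_0\log\frac{2m}{\epsilon\delta},\quad J=\lceil4L\rceil,\quad\sigma=\frac{\eta}{\sqrt{2L}},\quad T=\Big\lceil C_0m\log\frac{2m}\epsilon\Big\rceil .$$

### 4.1 Algorithmic scheme

The run is divided into *epochs*, which are specified in Section 4.2. The method accesses the least-squares problem under two conditions.

**Condition 4.1** (Inexact center). Each step has an approximate center $w'$ with $\|w'-w\|_H\le\eta$. For each returned $g$, a number $\nu$ with $0.9\|g\|_*\le\nu\le1.1\|g\|_*$ is available.

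**Condition 4.2** (Gaussian samples). Each epoch has a fixed matrix $C$ with $\|C\|\le1$ and a subspace $U$ that can only shrink during the epoch. At all times $\|Cv\|_H=\|v\|$ for $v\in U$. A *sample* is a point $w'+\sigma C\xi$, where $\xi$ is standard Gaussian in $U$ conditionally on the past.

> **Algorithm 2** (Inexact-LS). Set the base point $x=0$ at the start of every epoch. Repeat:
>
> **STEP 1.** Draw samples $\hat w_1,\dots,\hat w_J$. Query $p_i=(1-\tau)x+\tau\hat w_i$ to obtain $(e_i,g_i)$. If some $e_i\le\epsilon$, return $p_i$. Otherwise, if some $g_i=0$, return its minorant.
>
> **STEP 2.** Draw another sample $\tilde w$ and compute the estimates $\nu_i$. Query $i$ *passes* if $\langle g_i,x-\tilde w\rangle\le2\nu_i+e_i/2$.
>
> **STEP 3 (cut).** If some query passes, choose one and append with $(g_i,\nu_i,\tilde w)$. Draw a sample for the new state, let $\mathcal S$ consist of the rows whose residual there is at most $1/2$, and halve them at an approximate center.
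>
> **STEP 4 (move).** If no query passes, set $x\leftarrow(1-\tau)x+\tau w'$.
>
> **Output:** after $T$ cuts, or as soon as $N>T$, return $\sum_j\lambda_j\ell_j$.

Only a move needs $w'$ as an explicit vector. The next result shows that moves are rare.

**Proposition 4.3.** Suppose that Conditions 4.1 and 4.2 hold. Outside an event of probability $O((J+T)e^{-L})$ per iteration, Algorithm 2 solves the level problem and makes $O(\sqrt m\log(2/\epsilon))$ moves in each epoch.

### 4.2 Inexact subproblem solving and complexity analysis

Set $k=\lceil m^{0.105}\rceil$ and $K=\lceil m^{0.62}\rceil$. An *event* is the appending or halving of one row. Epochs are divided into *blocks*. A block ends after a move or when its event count reaches $k$. An epoch ends with the first block after which the epoch's event count is at least $K$.

**Starting an epoch.** Compute the current center $w^0$, the matrix $H^0$, and a matrix $C$ with $C^\top H^0C=I$. Write points as $w^0+Cv$, and put $\bar a=C^\top a$ for any vector $a$. Call the existing rows *old*, and let $A^0$ be the matrix of their vectors. The *image* of $v$ is the triple $(v,Cv,A^0Cv)$. Store the image of $\bar a$ for every old row.

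**Starting a block.** Rows appended during the current block are *pending*. We do not compute $\bar a$ for them. Let $E$ be the span of $\bar a$ over all other rows appended or halved in the epoch. We store an orthonormal basis $P$ of $E$ with its images. Define

$$\Pi=\Pi_{E^\perp},\qquad V=\operatorname{span}\{\Pi\bar a:a\text{ pending}\},\qquad U=(E+V)^\perp .$$

Draw independent standard Gaussian matrices with $m$ rows: one matrix $\Xi_0$ with $s_0=\lceil C_0k^3L\rceil$ columns, and $k(J+2)$ matrices with $s_1=\lceil16k^2/\sigma^2\rceil$ columns each. Compute all their images in one batch. For any of these matrices $\Xi$ and any vector $g$, the stored data give

$$P^\top\bar g=(CP)^\top g,\qquad \Xi^\top\Pi\bar g=(C\Xi)^\top g-\Xi^\top P(CP)^\top g. \tag{4.1}$$

**Solving.** In the coordinates $v$, the function $\Phi$ equals a constant plus $\|v\|^2$ plus the changes made to rows during the epoch. Write $v=Pv_1+v_2$ with $v_2\in E^\perp$. Introduce $\alpha\in\mathbb R^{s_0}$, replace $\|v_2\|^2$ by $\|\alpha\|^2$, and in each pending row replace $\langle\bar a,v_2\rangle$ by $\langle\Xi_0^\top\Pi\bar a,\alpha\rangle/\sqrt{s_0}$. Minimize this quadratic over $(v_1,\alpha)$ and define

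$$w'=w^0+C(Pv_1+v_2'),\qquad v_2'=\Pi_V\Xi_0\alpha/\sqrt{s_0}.$$

The vector $v_2'$ is not formed, but the numbers $\psi_j=\langle\bar a_j,v_2'\rangle$ are known for the pending rows. For a gradient $g$, let $\nu^2$ be the inverse quadratic form of the sketched matrix $H$ at $(P^\top\bar g,\ \Xi_0^\top\Pi\bar g/\sqrt{s_0})$.

**Sampling.** Take an unused $s_1$-column matrix $\Xi$. Find the least-norm $\beta$ with $\langle\Xi^\top\Pi\bar a_j,\beta\rangle=\psi_j$ for all pending rows. Add a solution of the homogeneous system so that $\|\beta\|=\sigma$, and abort if this is impossible. Return $w^0+C(Pv_1+\Pi\Xi\beta)$. Its image gives its residuals on the old rows. Residuals on the other rows are computed directly.

**Halving and closing a block.** Suppose first that halving $\mathcal S$ leaves the block's event count below $k$. We add the old rows of $\mathcal S$ to $E$ using their stored images, solve again, and halve at the new $w'$. The required residuals at $w'$ are known from $v_1$ and $\psi$.

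Otherwise we close the block. We compute $\bar a$ and its image for all pending rows in one batch and add these vectors to $E$. We then compute $w$ exactly and halve at $w$. The old rows of $\mathcal S$ are added to $E$ unless the epoch ends. A move also closes the block, after which $v_2'$ is recovered from the numbers $\psi_j$.

**Theorem 4.4.** With probability at least $1-\delta$, this implementation solves the level problem with $\tilde O(m)$ oracle calls and $\tilde O(m^{2.9})$ operations.

### 4.3 Min-max optimization

**Theorem 4.5.** Suppose that Assumption 2.1 holds, that $0<\epsilon\le GR$, and that a $\kappa$-best-response oracle with $\kappa\le\epsilon/(72\sqrt m)$ is available. With probability at least $1-\delta$, one can compute an $\epsilon$-saddle point of (1.1) with

$$\tilde O(m)\ \text{ oracle calls}\qquad\text{and}\qquad\tilde O(m^{2.9}+mn)\ \text{ operations}.$$

Here $\tilde O$ hides a fixed power of $\log(2mGR/(\epsilon\delta))$. In particular, a Lipschitz convex function can be minimized over $\mathcal X$ with $\tilde O(m)$ first-order calls and $\tilde O(m^{2.9})$ operations.

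**Corollary 4.6.** Let $\mathcal Y$ be the ball of radius $R$. Suppose that $f$ is convex-concave and $G$-Lipschitz on $2\mathcal X\times2\mathcal Y$, with a first-order oracle returning subgradients of norm at most $G$. With probability at least $1-\delta$, one can compute an $\epsilon$-saddle point with $\tilde O(mn)$ oracle calls and $\tilde O(m^{2.9}+mn^{2.9}+m^2n)$ operations. For $n\le m^{0.65}$, the latter bound is $\tilde O(m^{2.9})$.

**Remark 4.7.** The methods of [8, 9] need only a separation oracle and have smaller logarithmic factors. Our method uses function values, randomization and fast rectangular multiplication. Its constants are not intended for practice, and we do not analyze bit complexity.

## 5 Conclusion

Cubic arithmetic is not necessary for high-accuracy convex minimization with nearly linearly many subgradient queries. The same is true of convex-concave problems with a best-response oracle. We do not expect the exponent $2.9$ to be optimal, and it is natural to ask whether $\tilde O(m^\omega)$ operations suffice. A subcubic method for two large players with only a gradient oracle also remains open. Our bound on the number of moves uses a convex objective, which a general monotone operator does not provide.

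## Appendix A. Related Work

The scheme of Section 3 is closest to that of Atkinson and Vaidya [15]. They reset or drop constraints whose slack has doubled and count the remaining ones with a determinant. We use the same accounting idea with a quadratic penalty, so that the center update takes the form of an online Newton step [16]. Recovering a saddle point from the multipliers follows [17]. The recent preprint [18] also concerns optimal oracle complexity at quadratic work per iteration, and we claim no novelty for the cubic order in Theorem 3.2.

Querying between a base point and a proposed center is familiar from accelerated methods, from [19], and from anytime online-to-batch conversion [20]. Gaussian smoothing has been used to reduce the number of adaptive rounds in nonsmooth optimization [21]. Batched updates and sketched steps are central to fast interior-point methods for explicitly given programs [22, 23], where the constraints do not arrive from an oracle. The conditioning argument for adaptive products with a Gaussian matrix is standard; see [24].

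## Appendix B. Additional Proofs from Section 3

**Proof of Lemma 3.1.** Attach a number $\theta_j$ to each row. It equals $1+5c$ when the row is appended. When the row is halved, it is replaced by $\frac32\hat r_j+\frac12\theta_j$, where $\hat r_j$ is the residual at $w'$ just before halving. Define

$$Z=\sum_j\theta_j^2-\Phi(w),$$

which is initially zero. We prove by induction that $r_j\ge0.45$ and $1\le\theta_j\le1.6$ after every cut. Throughout, $\|a_j\|_*\le1$ and $\Phi(u)=\Phi(w)+\|u-w\|_H^2$. A superscript $+$ marks the state after an operation.

*Appending.* Put $\pi=\|a\|_*^2$ and $\rho=\langle a,w\rangle-b$. By (3.1), $c^2/1.21\le\pi\le c^2/0.81$ and $|\rho-1|\le0.001$. The Sherman–Morrison formula gives

$$w^+=w-\frac{\rho}{1+\pi}H^{-1}a,\qquad\Phi^+(w^+)=\Phi(w)+\frac{\rho^2}{1+\pi}.$$

Thus $\|w^+-w\|_H\le0.01$. The existing residuals remain at least $0.44$, and the new one is at least $0.99$. The quantity $Z$ increases by at most $1.025^2-0.999^2/(1+\pi)\le0.06$.

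*Halving.* For $j\in\mathcal S$, (3.2) gives $0.43\le\hat r_j\le0.53$, so the bounds on $\theta_j$ persist. We have $\nabla\Phi^+(w')=\nabla\Phi(w')$ and $H/4\preceq H^+\preceq H$. Hence

$$\|w^+-w'\|_{H^+}\le2\eta,\qquad\|w^+-w\|_{H^+}\le3\eta .$$

Rows outside $\mathcal S$ now have residual at least $\frac12-5\eta=0.45$. Rows in $\mathcal S$ have residual at least $0.86-2\eta$. This proves (a).

Moreover, $\Phi^+(w^+)\ge\Phi(w)+3\sum_{j\in\mathcal S}\hat r_j^2-4\eta^2$, and

$$\big(\tfrac32\hat r+\tfrac12\theta\big)^2-\theta^2-3\hat r^2=-\tfrac34(\theta-\hat r)^2 .$$

Since $\theta_j-\hat r_j\ge0.47$, halving decreases $Z$ by at least $0.16|\mathcal S|$. Therefore

$$Z\le0.06t-0.16N. \tag{B.1}$$

*Part (b).* Put $q_j(u)=\langle a_j,u\rangle-b_j-\theta_j$. When row $j$ is appended,

$$q_j(u)=\gamma_j\big(\langle g_j,u-\tilde w_j\rangle-5\nu_j\big).$$

Halving divides both $q_j$ and $\gamma_j$ by two, so this identity persists. Stationarity gives $w+\sum_jr_ja_j=0$. Consequently,

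$$\sum_jr_jq_j(u)=\sum_jr_j(r_j-\theta_j)+\langle w,w-u\rangle\ge-\tfrac12\big(Z+\|u\|^2\big). \tag{B.2}$$

Together with (B.1), this proves (b).

*Part (c).* At least $t/2$ rows have never been halved. When such a row $a_j$ was appended, $H$ dominated the matrix $H_j=I+\sum a_ia_i^\top$, where the sum is over earlier rows that have never been halved. Thus $a_j^\top H_j^{-1}a_j\ge c^2/1.21$. The determinant lemma yields

$$(1+c^2/1.21)^{t/2}\le\big(1+t\max_j\|a_j\|^2\big)^d .$$

Since $\frac12\log(1+c^2/1.21)\ge10^{-5}$, (c) follows. ∎

**Proof of Theorem 3.2.** Let $z^\star$ be a saddle point in the unit ball. Then $\langle F(z_j),z^\star-z_j\rangle\le0$, so $q_j(z^\star)\le0$. By (B.2), $Z\ge-1$ after every cut. Hence $\|w\|^2\le\Phi(w)\le2.56T+1\le4T$, and all returned vectors have norm at most $G$. By (B.1), $N\le T/2$ at the end.

Convexity, concavity and Lemma 3.1(b) give

$$\Big(\sum_j\lambda_j\Big)\big(f(\bar x,y)-f(x,\bar y)\big)\le\sum_j\lambda_j\langle F(z_j),z_j-u\rangle\le0.03T+\tfrac12\|u\|^2 .$$

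Also $\sum_j\lambda_j\ge0.45\max_j\|a_j\|/G$. Lemma 3.1(c) now gives the stated bound. There are $O(T)$ rank-one updates of $H^{-1}$, and each iteration updates the residuals in $O(Td)$ operations. ∎

## Appendix C. Additional Proofs from Section 4

**Proof of Proposition 4.3.** Condition 4.2 implies

$$|\langle g,Cv\rangle|\le\|g\|_*\|v\|\qquad(v\in U). \tag{C.1}$$

The samples in Steps 2 and 3 are drawn after the gradients or rows against which they are tested. By (C.1) and the Gaussian tail bound, each of these tests satisfies $|\langle g,\sigma C\xi\rangle|\le\eta\|g\|_*$, except with probability $2e^{-L}$. Thus (3.1) and (3.2) hold. In Step 1, each sample satisfies $\|\xi\|\le\sqrt m+\sqrt{2L}$, and hence $\tau\sigma\|\xi\|\le1$, except with probability $e^{-L}$. We exclude all these exceptions.

*The output is a solution.* The two early returns are clearly solutions. Otherwise every query has $e>\epsilon$. For a passing query,

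$$\langle g,x-w'\rangle\le2\nu+e/2+\eta\|g\|_* .$$

Since $p-w'=(1-\tau)(x-w')+\tau\sigma C\xi$, it follows that

$$\langle g,p-\tilde w\rangle\le2\nu+e/2+(1+2\eta)\|g\|_*\le5\nu+e/2 .$$

Therefore $\ell(u)\ge\langle g,u-\tilde w\rangle-5\nu+\epsilon/2$. For $\|u\|\le1$, Lemma 3.1(b) gives

$$\sum_j\lambda_j\ell_j(u)\ge\frac\epsilon2\sum_j\lambda_j+0.08N-0.03t-\frac12 .$$

If $N>T/2$, the right side is at least $0.01T-\frac12>0$. Otherwise $t=T$, and Lemma 3.1(c) gives $\max_j\|a_j\|\ge T/\epsilon$ for large $C_0$. Since $\|g_j\|\le1$, we obtain $\sum_j\lambda_j\ge0.45T/\epsilon$, and the right side is again positive.

*Moves are rare.* Fix an epoch and put $\mu_i=2(1-\tau/4)^i$. We claim that after $i$ moves,

$$\Pr\big[h(x+\tau\sigma C\xi)\le\mu_i\big]\ge\tfrac34, \tag{C.2}$$

where $\xi$ is standard Gaussian in the subspace $U_i$ that was current when $x$ was last set. For $i=0$ this follows from $h(0)\le1$, $\|C\|\le1$ and Markov's inequality.

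Assume (C.2), and consider an iteration with current subspace $U\subseteq U_i$. Let

$$\Omega=\{\xi\in U:h(x+\tau\sigma C\xi)\le\mu_i\}.$$

Take independent standard Gaussians $\xi\in U$ and $\xi''\in U_i\cap U^\perp$. Both $\xi+\xi''$ and $\xi-\xi''$ are standard Gaussian in $U_i$. With probability at least $1/2$, both satisfy the inequality in (C.2), and then $\xi\in\Omega$ by convexity. Thus $\Omega$ has measure at least $1/2$. By Fact 2.5, we may assume that the vector $\xi$ of each query in Step 1 lies within $1/\sigma$ of some $\xi'\in\Omega$.

Suppose that this query does not pass. Then $\langle g,x-w'\rangle\ge\|g\|_*+e/2$. By (C.1),

$$\mu_i\ge\ell(x+\tau\sigma C\xi')=e+\tau\langle g,x-w'\rangle+\tau\sigma\langle g,C(\xi'-\xi)\rangle\ge(1+\tau/2)e .$$

In particular $\mu_i>\epsilon$, and

$$h(p)\le(1+\tau/8)e\le(1-\tau/4)\mu_i=\mu_{i+1}. \tag{C.3}$$

Put $x^+=(1-\tau)x+\tau w'$, so that $p=x^++\tau\sigma C\xi$. Suppose that (C.2) fails for $x^+$, $U$ and $\mu_{i+1}$. Then, except with probability $(3/4)^J\le e^{-L}$, some query has $h(p)>\mu_{i+1}$. By (C.3) that query passes, so no move occurs. Every move therefore preserves (C.2).

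A move requires $\mu_i>\epsilon$. Hence an epoch contains at most $1+4\tau^{-1}\log(2/\epsilon)$ moves. ∎

**Proof of Theorem 4.4.** We verify the two conditions inductively, up to the first exceptional event, and then count operations. In Steps 1–4, points and matrices are written in the coordinates $v$ of the epoch.

*Step 1: structure of the quadratic.* The regularizer and the old rows contribute the identity at the start of the epoch. All later changes to old rows involve vectors in $E$. Their contribution to $H$ therefore remains block diagonal with respect to $E\oplus E^\perp$, positive definite on $E$, and equal to the identity on $E^\perp$. The other rows add positive semidefinite terms. Hence

$$H\succeq\Pi. \tag{C.4}$$

Every change made during the epoch involves a vector in $E+V$. Thus the center lies in $E+V$, and $H$ is the identity on $U$. The subspace $E+V$ only grows during the epoch. Finally, $\|C\|\le1$, because the matrix $H^0$ in the original coordinates dominates $I$.

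Let $v_2^\star$ be the $E^\perp$-component of the center. It vanishes at the start of a block, and enlarging $E$ cannot increase its norm. A block has at most $k$ iterations. By Lemma 3.1(a) and (C.4),

$$\|v_2^\star\|\le0.06k. \tag{C.5}$$

*Step 2: adaptivity of the sketch.* Let $E_0$ be the value of $E$ at the start of the block. Let $W$ be spanned by the projections onto $E_0^\perp$ of the vectors $\bar g$ returned in the block and of the old rows added to $E$ before the block closes. Then $\dim W\le k(J+1)$. Every vector $\Pi\bar g$ used in (4.1) lies in $W$, so the run depends on $\Xi_0$ only through $\Xi_0^\top u$ for $u\in W$.

Apply Gram–Schmidt to the generators of $W$ in the order in which they appear. Each new unit vector is determined by the previously revealed products and by independent randomness. It is also orthogonal to the previous unit vectors. Its product with $\Xi_0^\top$ is therefore a fresh standard Gaussian vector.

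Thus $\Xi_0^\top$ restricted to $W$ is a standard Gaussian matrix, padded with independent columns if the block ends early. Put $\varepsilon_0=\eta/(2k)$. For large $C_0$, Fact 2.5 shows that, except with probability $2e^{-L}$, the operator

$$M=\big(\Pi_V\Xi_0\Xi_0^\top\Pi_V/s_0\big)^{-1}\quad\text{on }V$$

satisfies $\|M-I\|\le\varepsilon_0$. This holds simultaneously for all subspaces $V\subseteq W$.

*Step 3: Condition 4.1.* The least value of $\|\alpha\|^2$ subject to $\Pi_V\Xi_0\alpha/\sqrt{s_0}=v_2$ is $v_2^\top Mv_2$. Therefore $w'$ minimizes

$$\Phi(v)+v_2^\top(M-I)v_2\quad\text{over }E\oplus V .$$

By (C.4), the matrix $\tilde H$ of this quadratic lies between $(1-\varepsilon_0)H$ and $(1+\varepsilon_0)H$ on $E\oplus V$. The two minimizers differ by $-\tilde H^{-1}(M-I)v_2^\star$. Using (C.4) and (C.5),

$$\|w'-w\|_H\le\frac{\varepsilon_0}{1-\varepsilon_0}\|v_2^\star\|\le\eta .$$

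In particular $\|v_2'\|\le k$. To estimate $\|g\|_*$, apply the same matrix comparison with $V$ enlarged by $\Pi\bar g$. It shows that $\nu^2$ lies between $\|g\|_*^2/(1+\varepsilon_0)$ and $\|g\|_*^2/(1-\varepsilon_0)$.

*Step 4: Condition 4.2.* The equations for $\beta$ say exactly that $\Pi_V\Xi\beta=v_2'$. The matrix $\Xi$ is unused and $\dim V\le k$. By Fact 2.5, the smallest singular value of $\Xi^\top$ on $V$ is at least $\sqrt{s_1}/2$, except with probability $2e^{-L}$.

The least-norm solution then has norm at most $2k/\sqrt{s_1}\le\sigma/2$. Since $s_1>k$, it can be extended to a solution of norm $\sigma$. The choice of $\beta$ and the decision to abort depend on $\Xi$ only through $\Pi_V\Xi$, which is independent of $\Pi_U\Xi$. Hence

$$\Pi\Xi\beta=v_2'+\Pi_U\Xi\beta=v_2'+\sigma\xi,$$

where $\xi$ is standard Gaussian in $U$.

*Step 5: counting.* There are at most $3T$ events, including the last halving. Hence there are $\tilde O(m/K)$ epochs. By Proposition 4.3, there are $\tilde O(m^{3/2}/K)=\tilde O(m^{0.88})$ moves. The number of blocks is $\tilde O(m/k+m^{0.88})=\tilde O(m^{0.895})$. The numbers of iterations and oracle calls are both $\tilde O(m)$.

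There are $\tilde O(m)$ rows. Starting an epoch therefore takes $\tilde O(m^{2.372})$ operations by Fact 2.4. The same bound covers the exact computation of the final multipliers.

Starting or closing a block multiplies dense matrices of size $\tilde O(m)\times m$ by $\tilde O(k^3)=\tilde O(m^{0.315})$ vectors. This takes $\tilde O(m^{2.001})$ operations, which also covers forming $w$ or $w'$ once.

Within a block, $\dim E=O(K)$. Each of the following takes $\tilde O(mK)$ operations:

- one evaluation of (4.1);
- one Gram–Schmidt step with images;
- forming a sample and all its residuals.

The coordinates of a row that lies in $E$ are computed once, since later basis vectors are orthogonal to it. Each iteration uses $\tilde O(k)$ evaluations of (4.1) and solves $\tilde O(1)$ systems of dimension $\tilde O(K)$. Each event causes at most one Gram–Schmidt step. The totals are as follows.

| Work | Number | Cost of each | Total |
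|---|---|---|---|
| Epochs | $\tilde O(m^{0.38})$ | $\tilde O(m^{2.372})$ | $\tilde O(m^{2.752})$ |
| Blocks | $\tilde O(m^{0.895})$ | $\tilde O(m^{2.001})$ | $\tilde O(m^{2.896})$ |
| Iterations and events | $\tilde O(m)$ | $\tilde O(K^3+kmK)$ | $\tilde O(m^{2.86})$ |

We abort a run that exceeds these counts. Each iteration has $O(J+T)$ exceptional events, each of probability at most $2e^{-L}$. For large $C_0$, a union bound gives total failure probability at most $\delta$. ∎

**Proof of Theorem 4.5.** Rescale so that $R=1$. We maintain $\hat x\in\mathcal X$, $\hat y\in\mathcal Y$ and numbers $\Lambda_\pm$ with

$$\varphi(\hat x)\le\Lambda_+,\qquad\min_{x\in\mathcal X}f(x,\hat y)\ge\Lambda_- .$$

One call at $\hat x=0$ initializes them with $\Lambda_+=f(0,\hat y)+\kappa$ and $\Lambda_-=f(0,\hat y)-G$.

While $\Lambda_+-\Lambda_->\epsilon$, let $\Lambda$ be their midpoint and define

$$h(u)=\max\Big\{\frac{\varphi(u)-\Lambda}{8G},\ \|u\|-1\Big\}\quad(\|u\|\le2),\qquad h(u)=\|u\|-1\quad(\|u\|>2).$$

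We have $\varphi(0)-\Lambda\le2G$. The first term is therefore at most $(2+\|u\|)/8$, which is at most $\|u\|-1$ when $\|u\|\ge3/2$. Thus $h$ is convex and 1-Lipschitz, with $h(0)\le1$.

A best response gives an affine minorant of the first term. This minorant is also at most $(2+\|u\|)/8$ everywhere, so it minorizes $h$ globally. At a query with $\|p\|\le2$, return either this minorant or a tangent of $\|u\|-1$, whichever is larger at $p$. At other queries return the tangent. The error is at most $\kappa/(8G)$, so this is a valid oracle for the level problem with accuracy $\epsilon'=\epsilon/(72G)$. Apply Theorem 4.4.

Suppose that it returns a point $p$. Then $h(p)\le2\epsilon'$. The projection of $p$ onto $\mathcal X$ has $\varphi$-value at most $\Lambda+18G\epsilon'=\Lambda+\epsilon/4$. We update $\hat x$ and $\Lambda_+$ accordingly.

Otherwise it returns a combination of minorants that is positive on $\mathcal X$. Tangents of $\|u\|-1$ are nonpositive there, so deleting them preserves positivity. Let $\bar y$ be the average of the remaining best responses, weighted as in the combination. Concavity in $y$ gives $f(x,\bar y)\ge\Lambda$ for all $x\in\mathcal X$. We set $\hat y=\bar y$ and $\Lambda_-=\Lambda$. Forming $\bar y$ takes $\tilde O(mn)$ operations.

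In both cases $\Lambda_+-\Lambda_-$ shrinks by a factor of at least $4/3$. Hence $O(\log(2G/\epsilon))$ level problems suffice. Dividing $\delta$ among them completes the proof. ∎

**Proof of Corollary 4.6.** Compute each $\kappa$-best response by applying the minimization case of Theorem 4.5 to $-f(x,\cdot)$. This uses $\tilde O(n)$ first-order calls and $\tilde O(n^{2.9}+mn)$ operations, where the second term covers handling full gradients. The outer method requests $\tilde O(m)$ responses. Its analysis permits arbitrary valid oracle answers, so a union bound over the inner runs proves the claim. ∎
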